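\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{theorem}{section} \numberwithin{equation}{section}
\newcommand{\sym}{\operatorname{sym}^2}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\one}{\mathbf{1}}
\allowdisplaybreaks

\begin{document}

\title[The third moment of symmetric square $L$--functions]{The third moment of symmetric square $L$--functions in the weight aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the harmonic third moment of the central values of symmetric square $L$--functions of level one Hecke eigenforms, averaged smoothly over the weight. Only an upper bound was known. The formula consists of the polynomial predicted by Conrey, Farmer, Keating, Rubinstein and Snaith, a secondary term proportional to $\zeta(1/2)^7$ which their recipe does not produce, and an error term of square-root size. We also deduce a formula for the second moment without harmonic weights.
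\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the central values $L(1/2,\sym f)$, where $f$ runs over the set $H_k$ of normalized Hecke cusp forms of even weight $k$ for $\mathrm{SL}_2(\mathbb Z)$, and $k$ is of size $K$. We fix $h\in C_c^\infty(0,\infty)$ and count each form with its harmonic weight
\[
\omega_f=\frac{2\pi^2}{(k-1)L(1,\sym f)}.
\]

Khan \cite{K} evaluated the second moment in this family. For the third moment, Das and Khan \cite{DK} proved the upper bound $O(K^{1+\varepsilon})$, and to our knowledge no asymptotic formula has been obtained. Our main result is the following.

\begin{theorem}\label{thm1}
There is an explicit polynomial $P$ of degree $6$, with leading coefficient $\zeta(3/2)/45\zeta(3)$, such that
\begin{align*}
\sum_{k\ \mathrm{even}}h\Big(\frac{k-1}{K}\Big)\sum_{f\in H_k}\omega_fL(\tfrac12,\sym f)^3
&=\frac12\int_0^\infty h\Big(\frac tK\Big)P(\log t)\,dt\\
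&\qquad+\frac{6\,\Gamma(\frac14)^4\zeta(\frac12)^7}{\pi^{5/2}}\int_0^\infty h\Big(\frac tK\Big)\frac{dt}{\sqrt t}+O_{h,\varepsilon}(K^{\varepsilon}).
\end{align*}
\end{theorem}

The formula also holds with shifts. Put $\xi(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$,
\[
g(s)=(2\pi^{3/2})^{-s}\frac{\Gamma(\frac34+\frac s2)}{\Gamma(\frac34)},\qquad
\Lambda_f(s)=g(s)\frac{\Gamma(k-\frac12+s)}{\Gamma(k-\frac12)}L(\tfrac12+s,\sym f),
\]
and for $\bs=(s_1,s_2,s_3)$ let
\begin{align}
A(\bs)&=g(s_1)g(s_2)g(s_3)Z(\bs),\quad Z(\bs)=\frac{\zeta(\frac32+s_1+s_2+s_3)}{\zeta(3+2s_1+2s_2+2s_3)}\prod_{i\leq j}\zeta(1+s_i+s_j),\label{defA}\\
R(\bs)&=\frac{12\sqrt2\,\pi^{9/4}}{\Gamma(\frac34)^3}\prod_{j=1}^3\frac{\xi(\frac12+s_j)}{\Gamma(\frac14+\frac{s_j}2)\Gamma(\frac14-\frac{s_j}2)}\prod_{\pm,\pm}\xi(\tfrac12+s_1\pm s_2\pm s_3).\label{defR}
\end{align}
For $\eta\in\{\pm1\}^3$ we write $\eta\bs=(\eta_1s_1,\eta_2s_2,\eta_3s_3)$ and $\eta\cdot\bs=\sum_j\eta_js_j$.

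\begin{theorem}\label{thm2}
Let $0<\varepsilon<1/4$. Uniformly for $|\alpha_1|,|\alpha_2|,|\alpha_3|\leq\varepsilon/4$ we have
\begin{align*}
&\sum_{k\ \mathrm{even}}h\Big(\frac{k-1}{K}\Big)\sum_{f\in H_k}\omega_f\Lambda_f(\alpha_1)\Lambda_f(\alpha_2)\Lambda_f(\alpha_3)\\
&\qquad\qquad=\int_0^\infty h\Big(\frac tK\Big)\bigg(\frac12\sum_{\eta\in\{\pm1\}^3}A(\eta\ba)t^{\eta\cdot\ba}+\frac{R(\ba)}{\sqrt t}\bigg)dt+O_{h,\varepsilon}(K^\varepsilon).
\end{align*}
The singularities of the sum over $\eta$ are removable.
\end{theorem}

The sum over $\eta$ is the main term given by the recipe of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS}. The family has about $K^2$ members, each with weight about $1/K$, so an error $O(K^\varepsilon)$ represents square-root cancellation. Thus their prediction holds with an error $O(K^{1/2})$, but it reaches square-root accuracy only after the term $R$ is added.

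A shift equal to $1/2$ cancels the harmonic weight. This gives the following.

\begin{corollary}\label{cor}
There are polynomials $P_1,P_2$ depending on $h$, with $\deg P_1\leq3$, such that
\[
\sum_{k\ \mathrm{even}}h\Big(\frac{k-1}{K}\Big)\sum_{f\in H_k}L(\tfrac12,\sym f)^2=K^2P_1(\log K)+KP_2(\log K)+O_{h,\varepsilon}(K^{1/2+\varepsilon}).
\]
\end{corollary}

The first moment of symmetric square $L$--functions can be computed for a single weight. An exact formula goes back to Zagier \cite{Za}, and Balkanova and Frolenkov \cite{BF} obtained a precise asymptotic formula. Khan \cite{K} mollified the second moment over the full family and proved non-vanishing for a positive proportion of the forms. The second moment was studied in the level aspect by Iwaniec and Michel \cite{IM} and by Blomer \cite{Bl}, and in short spectral intervals by Khan and Young \cite{KY}.

The closest analogue of our secondary term occurs in another symplectic family. Soundararajan \cite{So} evaluated the third moment of quadratic Dirichlet $L$--functions of conductor up to $X$. Diaconu, Goldfeld and Hoffstein \cite{DGH} conjectured an additional term of size $X^{3/4}$. It was obtained conditionally by Zhang \cite{Zh} and unconditionally by Diaconu and Whitehead \cite{DW}. That term also contains $\zeta(1/2)^7$, and it too is smaller than the main term by about the fourth root of the size of the family.

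Following the approach of \cite{DGH}, we study a Dirichlet series in $k$ and continue it with the help of functional equations. All of our computations take place with the shifts far to the right of the critical strip. There we use the Petersson formula and Poisson summation, as in \cite{K,DK}. After summation in all three variables we meet complete exponential sums whose level varies with the dual variables. The key point, Lemma \ref{complete}, is that the terms coming from the Hecke relations turn them into Weyl sums for roots of quadratic congruences, with no congruence condition left on the modulus. Such sums are governed by the spectrum of $\mathrm{SL}_2(\mathbb Z)$, as in the work of Bykovskii \cite{By}, Hejhal \cite{He} and Duke, Friedlander and Iwaniec \cite{DFI}. Since there are no exceptional eigenvalues, they have square-root cancellation, apart from a main term when the quadratic polynomial is reducible (for this main term see also \cite{DM}). The reducible polynomials produce $R(\ba)$. Finally, Cauchy's formula and the functional equations bring the shifts back to the central point.

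\section{Background}

Let $\lambda_f(n)$ be the normalized Hecke eigenvalues of $f\in H_k$. For $\Re(s)>1$ we have
\[
L(s,\sym f)=\zeta(2s)\sum_{n\geq1}\frac{\lambda_f(n^2)}{n^s}.
\]
By Shimura \cite{Sh} and Zagier \cite{Za}, the function $\Lambda_f(s)$ is entire and even. For fixed $\sigma\geq1$ the Phragm\'en--Lindel\"of principle gives
\begin{equation}\label{trivial}
\Lambda_f(s)\ll k^\sigma\qquad(|\Re(s)|\leq\sigma).
\end{equation}

The Petersson formula \cite[Chapter 14]{IK} states that for even $k\geq2$,
\begin{equation}\label{petersson}
\sum_{f\in H_k}\omega_f\lambda_f(m)\lambda_f(n)=\one_{m=n}+2\pi i^{-k}\sum_{c\geq1}\frac{S(m,n;c)}{c}J_{k-1}\Big(\frac{4\pi\sqrt{mn}}{c}\Big).
\end{equation}
Here $|S(m,n;c)|\leq\tau(c)(m,n,c)^{1/2}c^{1/2}$ by Weil's bound. In particular $\sum_{f\in H_k}\omega_f\ll1$.

If $G$ is periodic modulo $c$, then $\sum_{n\geq1}G(n)n^{u-1}$ is a combination of Hurwitz zeta-functions, and its only possible pole is at $u=0$. For $\Re(u)>1$, Hurwitz's formula shows that its continuation equals
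\begin{equation}\label{hurwitz}
\frac{c^{u-1}\Gamma(u)}{(2\pi)^u}\sum_{\ell\neq0}(i\ell)^{-u}\sum_{n\bmod c}G(n)e\Big(\frac{\ell n}{c}\Big).
\end{equation}
Powers are always principal values, and $e(x)=e^{2\pi ix}$.

The Weyl sums are
\[
W(D,n;c)=\sum_{\substack{y\bmod c\\y^2+D\equiv0\bmod c}}e\Big(\frac{ny}{c}\Big).
\]
For $D\neq0$ we have the trivial bound $W(D,n;c)\ll|D|^{1/2}\tau(c)$.

We write $\sigma_a(n)=\sum_{d|n}d^a$ and $\Sigma=s_1+s_2+s_3$. A function has \emph{polynomial growth} if it is bounded by a polynomial in the absolute values of its complex arguments, whenever their real parts stay in a compact subset of the stated range.

\section{Preliminary Lemmas}

We start with the Hecke relations.

\begin{lemma}\label{hecke}
Let $\zeta^*(\bs)=\zeta(1+s_2+s_3)\prod_j\zeta(1+2s_j)$. If all $\Re(s_j)>1/2$, then
\[
\prod_{j=1}^3L(\tfrac12+s_j,\sym f)=\zeta^*(\bs)\sum_{d,n_1,n_2,n_3\geq1}\frac{\mu^2(d)\lambda_f(n_1^2)\lambda_f((dn_2n_3)^2)}{d^{1+s_2+s_3}\prod_jn_j^{1/2+s_j}}.
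\]
If the product of the two eigenvalues is replaced by $\one_{n_1=dn_2n_3}$, the right side becomes $Z(\bs)$.
\end{lemma}

\begin{proof}
We have $\lambda_f(p^{2i})\lambda_f(p^{2j})=\sum_{0\leq t\leq2\min(i,j)}\lambda_f(p^{2(i+j-t)})$. Write $t=2r+\delta$ with $\delta\in\{0,1\}$, and $i=i'+r+\delta$, $j=j'+r+\delta$. Then $i',j',r\geq0$ are unrestricted and $i+j-t=i'+j'+\delta$. The variables $r$ and $\delta$ give $\zeta(1+s_2+s_3)$ and the sum over $d$, respectively. The second claim is immediate.
\end{proof}

Next we sum the Bessel functions over the weight. Let
\[
B_v(x)=\sum_{k\geq2\ \mathrm{even}}i^{-k}(k-1)^{-v}J_{k-1}(x).
\]
Since $|J_n(x)|\leq\min\{1,(x/2)^n/n!\}$, this is entire in $v$. The same bound gives $B_v(x)\ll x$ for $x\leq1$, uniformly in vertical strips, and $B_v(x)\ll x^4$ for $x\geq1$ and $\Re(v)\geq-3$.

\begin{lemma}\label{bessel}
There are functions $b_j^\pm(v)$, holomorphic and of polynomial growth for $\Re(v)<0$, with
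\[
b_0^\pm(v)=\pm\frac{i}{4\sqrt\pi}\Gamma\Big(\frac{1-v}2\Big)(\pm2i)^{-v/2},
\]
such that the following holds. Fix an integer $J\geq0$ and a vertical strip in $\Re(v)\leq-2J-1$. There is a constant $C$ such that, for $v$ in the strip and $x\geq1$,
\[
B_v(x)=\sum_\pm\sum_{0\leq j<J}b_j^\pm(v)e^{\pm ix}x^{-v/2-j}+O\big(|v|^Cx^{-\Re(v)/2-J}\big).
\]
\end{lemma}

\begin{proof}
For odd $n$ we have $i^{-n-1}J_n(x)=\frac i{2\pi}\int e^{ix\cos\theta+in\theta}d\theta$, the integral being over a horizontal segment of length $2\pi$ in the upper half-plane. For $\Re(v)<0$, Lipschitz's formula gives
\[
\sum_{n\geq1\ \mathrm{odd}}n^{-v}e^{in\theta}=\frac{\Gamma(1-v)}2\sum_{m\in\mathbb Z}(-1)^m\big(-i(\theta+\pi m)\big)^{v-1}.
\]
Unfolding, we get
\[
B_v(x)=\frac{i\Gamma(1-v)}{4\pi}\sum_\pm\pm\int e^{\pm ix\cos\theta}(-i\theta)^{v-1}d\theta,
\]
where the path may be taken to be the real line, indented above $0$. On it $|\arg(-i\theta)|\leq\pi/2$, so $\Gamma(1-v)(-i\theta)^{v-1}\ll|v|^C|\theta|^{\Re(v)-1}$. Hence the range $|\theta|\geq\pi/3$ contributes $O(|v|^C)$.

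In the remaining range put $u=2\sin(\theta/2)$, so that $\cos\theta=1-u^2/2$ and $|u|\leq1$. We take the indentation to be the semicircle $|u|=\frac12(x|v|)^{-1/2}$, on which $e^{\mp ixu^2/2}$ is bounded. Along the whole path,
\[
(-i\theta)^{v-1}d\theta=\Big(\sum_{j<J}c_j(v)(-iu)^{2j}+O\big(|v|^J|u|^{2J}\big)\Big)(-iu)^{v-1}du,
\]
where the $c_j$ are polynomials and $c_0=1$. The $O$--term contributes $O(|v|^Cx^{-\Re(v)/2-J})$. In the other terms we restore the range $|u|\geq1$, at a cost of $O(|v|^C)$, and use
\[
\int e^{\mp ixu^2/2}(-iu)^{\lambda-1}du=\frac{\pi(\pm ix/2)^{-\lambda/2}}{\Gamma(1-\lambda/2)}
\]
with $\lambda=v+2j$. This is Euler's integral for $0<\Re(\lambda)<2$, and it extends analytically to $\Re(\lambda)<2$. Stirling's formula bounds $b_j^\pm$, and the duplication formula gives $b_0^\pm$.
\end{proof}

For $\bl=(\ell_1,\ell_2,\ell_3)\in\mathbb Z^3$ define
\begin{align*}
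\mathcal S(\bl,d;c)&=\sum_{n_1,n_2,n_3\bmod c}S\big(n_1^2,(dn_2n_3)^2;c\big)e\Big(\frac{2dn_1n_2n_3+\ell_1n_1+\ell_2n_2+\ell_3n_3}{c}\Big),\\
\mathcal T(\bl;q)&=\sum_{\substack{cd=q\\d|\ell_1}}\frac{\mu^2(d)}{c^2}\,\mathcal S\big((\ell_1/d,\ell_2,\ell_3),d;c\big).
\end{align*}
If all $\ell_j\neq0$, we also put
\[
r(\bl)=\prod_p\Big(p^{\lfloor\min(a,b)/2\rfloor}+\one_{1\leq a\leq b}\,p^{\lceil a/2\rceil-1}\Big),\qquad a=v_p(\ell_1),\quad b=\min\{v_p(\ell_2),v_p(\ell_3)\}.
\]

\begin{lemma}\label{complete}
Let $L=\ell_1\ell_2\ell_3\neq0$. There are integers $\beta(m,n)\ll L^2$, depending on $\bl$ but not on $q$, such that
\[
\mathcal T(\bl;q)=\sum_{\substack{(mn)^2|L\\m|q}}\beta(m,n)\,W\Big(\frac{L}{(mn)^2},n;\frac qm\Big)\qquad\text{and}\qquad\sum_{(mn)^2|L}\beta(m,n)\frac{\sigma_{-1}(n)}{m}=r(\bl).
\]
\end{lemma}

\begin{proof}
We open the Kloosterman sum, with variable $x$, and substitute $y=n_1+\bar xdn_2n_3$. This gives
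\begin{equation}\label{opened}
\mathcal S\big((\ell_1/d,\ell_2,\ell_3),d;c\big)=\sideset{}{^*}\sum_{x\bmod c}\ \sum_{y,n_2,n_3\bmod c}e\Big(\frac{\ell_1y}{q}+\frac{xy^2-\bar x\ell_1n_2n_3+\ell_2n_2+\ell_3n_3}{c}\Big).
\end{equation}
For rational $t$ we have $e(t)=\prod_pe_p(t)$, where $e_p(t)=e(\{t\}_p)$ and $\{t\}_p$ is the $p$--adic fractional part. So \eqref{opened} and the Weyl sums factor over the primes. The $p$--factor is obtained by replacing $e$ with $e_p$ and summing modulo the $p$--part of the modulus.

Fix $q$. The $p$--factor of \eqref{opened} depends on $d$ only through $\delta=v_p(d)$, since we may divide $x,n_2,n_3$ by the unit $d/p^\delta$. In the same way, rescaling $y$ shows that the $p$--factor of $W(L/(mn)^2,n;q/m)$ depends only on $i=v_p(m)$ and $j=v_p(n)$. We call it $[i,j]$, and we put $[i,j]=0$ if $p^i\nmid q$ or $j<0$. It therefore suffices to work at one prime.

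Let $\gamma=v_p(c)=v_p(q)-\delta$. Put $\theta_\gamma=\varphi(p^{\gamma/2})$ for even $\gamma$ and $\theta_\gamma=0$ for odd $\gamma$. Evaluating the Ramanujan sum, we have
\[
\sideset{}{^*}\sum_{x\bmod p^\gamma}\ \sum_{y\bmod p^\gamma}e_p(xy^2/c)=p^\gamma\theta_\gamma.
\]
If $\gamma<a$, then $e_p(\ell_1y/q)=1$ and the sum over $n_2,n_3$ equals $p^{2\gamma}\one_{\gamma\leq b}$. If $\gamma\geq a$, then the sum over $n_2,n_3$ equals $\one_{a\leq b}\,p^{\gamma+a}e_p(x\ell_2\ell_3/\ell_1c)$. For $a\leq b$ let
\[
V=p^{-\gamma}\sum_{y\bmod p^\gamma}e_p\Big(\frac{\ell_1y}q\Big)\sideset{}{^*}\sum_{x\bmod p^\gamma}e_p\Big(\frac{x(y^2+L/\ell_1^2)}{c}\Big)=[\delta,a-\delta]-[\delta+1,a-\delta-1],
\]
where we evaluated the Ramanujan sum again. Note that $V=\theta_\gamma$ when $\gamma<a$. In all cases, then, the $p$--factor of $c^{-2}\mathcal S$ is
\[
\one_{\gamma<a,\,\gamma\leq b}\,p^\gamma\theta_\gamma+\one_{a\leq b}\,p^a\big(V-\one_{\gamma<a}\theta_\gamma\big).
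\]

We now sum over $0\leq\delta\leq\min\{1,a,v_p(q)\}$. The terms $V$ telescope to $[0,a]-[2,a-2]$. For the other terms, suppose that $2i<a$ and $2i\leq b$. Then $p$ divides $L/p^{4i}$, so every root $y$ occurring in $[2i,0]$ is divisible by $p$. To the modulus $1$ or $p$ the only root is $0$. To a modulus $p^t$ with $t\geq2$, the set of roots is invariant under $y\mapsto y+p^{t-1}$, so the sum vanishes. Hence
\[
[2i,0]=\one_{v_p(q)\in\{2i,2i+1\}}=\sum_\delta\one_{\gamma=2i}.
\]
The $p$--factor of $\mathcal T(\bl;q)$ is therefore
\[
\sum_{2i<a,\ 2i\leq b}p^{2i}\varphi(p^i)[2i,0]+\one_{a\leq b}\,p^a\Big([0,a]-[2,a-2]-\sum_{2i<a}\varphi(p^i)[2i,0]\Big).
\]
Its coefficients are independent of $q$ and at most $p^{3a/2}$ in absolute value. This proves the first identity.

For the second, replace $[i,j]$ by $p^{-i}\sigma_{-1}(p^j)$ whenever $j\geq0$. We get $1$ if $a=0$, and $p^{\lfloor b/2\rfloor}$ if $a>b$. If $1\leq a\leq b$ and $I=\lceil a/2\rceil-1$, we get
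\[
p^I+p^a\Big(1+\frac1p-\Big(1+\frac1p-\frac1{p^{I+1}}\Big)\Big)=p^{\lceil a/2\rceil-1}+p^{\lfloor a/2\rfloor}.\qedhere
\]
\end{proof}

\begin{lemma}\label{euler}
Let $u_j=\frac14+\frac\Sigma2-s_j$, and suppose that all $\Re(u_j)>1$. Then
\[
\zeta^*(\bs)\sum_{\substack{\ell_1,\ell_2,\ell_3\geq1\\\ell_1\ell_2\ell_3=\square}}\frac{r(\bl)}{\ell_1^{u_1}\ell_2^{u_2}\ell_3^{u_3}}=\zeta(\tfrac12+\Sigma)\prod_{j=1}^3\zeta(2u_j)\zeta(\tfrac12+s_j).
\]
\end{lemma}

\begin{proof}
Let $X_j=p^{-u_j}$ and $x_j=p^{-1/2-s_j}$, so that $x_1=X_2X_3$, $x_2=X_1X_3$ and $x_3=X_1X_2$. Since $p^{\lfloor t/2\rfloor}=\sum_{2i\leq t}\varphi(p^i)$, the term $p^{\lfloor\min(a,b)/2\rfloor}$ contributes
\[
\frac{1-x_1x_2x_3}{1-px_1x_2x_3}\cdot\frac{1+x_1+x_2+x_3}{\prod_j(1-X_j^2)}
\]
to the Euler factor of the sum. Separating odd and even $a$, the other term contributes
\[
\frac{x_1(x_2+x_3)+x_1x_2x_3(1+x_1)}{(1-px_1x_2x_3)(1-X_2^2)(1-X_3^2)}.
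\]
We have $x_1(1-X_1^2)=x_1-x_2x_3$. Over the denominator $(1-px_1x_2x_3)\prod_j(1-X_j^2)$, the total numerator is thus
\[
(1-x_1x_2x_3)(1+x_1+x_2+x_3)+(x_1-x_2x_3)(x_2+x_3+x_2x_3+x_1x_2x_3)=(1-x_2x_3)\prod_j(1+x_j).
\]
The Euler factor of $\zeta^*(\bs)$ is $(1-x_2x_3)^{-1}\prod_j(1-x_j^2)^{-1}$, and the lemma follows.
\end{proof}

\section{Weyl sums}

This section is devoted to the following proposition. The method is classical \cite{By,He,DFI}. We give the proof because we need polynomial uniformity in every parameter, including for square discriminants.

\begin{proposition}\label{weyl}
Let $D\neq0$ and $n\geq1$. The series $\mathcal W(s)=\sum_{c\geq1}W(D,n;c)c^{-s}$ continues to $\Re(s)>1/2$. It is holomorphic there unless $-D$ is a square. In that case its only singularity is a simple pole at $s=1$, with residue $12\sigma_{-1}(n)/\pi^2$. There is an absolute constant $A_0$ such that
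\[
(s-1)\mathcal W(s)\ll_\varepsilon|2Dns|^{A_0}\qquad(\Re(s)\geq\tfrac12+\varepsilon).
\]
\end{proposition}

We first need a lemma on Selberg's Poincar\'e series \cite{Se,GS}. For $\Gamma=\mathrm{PSL}_2(\mathbb Z)$, $\tau=x+iy$ and $\Re(s)>1$, let
\[
U(\tau,s)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}(\Im\gamma\tau)^se(n\gamma\tau),\qquad\phi(s)=\frac{\sqrt\pi\,\Gamma(s-\frac12)\sigma_{1-2s}(n)}{\Gamma(s)\zeta(2s)}.
\]
In this section the exponents $O(1)$ are absolute, while other implied constants may depend on $\varepsilon$.

\begin{lemma}\label{poincare}
The function $U(\tau,s)$ continues holomorphically to $\Re(s)>1/2$. For $\frac12+\varepsilon\leq\Re(s)\leq2$ and $y\geq1/2$,
\[
U(\tau,s)=\phi(s)y^{1-s}+O\big(|2ns|^{O(1)}y^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
For $\Re(s)>1$ the series is bounded on $\Gamma\backslash\mathbb H$, by comparison with the Eisenstein series, and it is orthogonal to the constants. With $\Delta=y^2(\partial_x^2+\partial_y^2)$ we have
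\[
\big(\Delta+s(1-s)\big)U(\cdot,s)=-4\pi ns\,U(\cdot,s+1).
\]
On the orthogonal complement of the constants, the spectrum of $-\Delta$ lies in $[1/4,\infty)$. The distance from $s(1-s)$ to this set is at least $(\Re(s)-1/2)^2$. The resolvent therefore continues $U(\cdot,s)$ to $\Re(s)>1/2$, with $\|U(\cdot,s)\|_2\ll n|s|$.

A hyperbolic unit ball at height $y\geq1/2$ covers each point of $\Gamma\backslash\mathbb H$ at most $O(y)$ times. Interior elliptic estimates on this ball show that $U(\tau,s)$ is holomorphic in $s$ for each $\tau$, and that $y\,\partial_xU\ll|2ns|^{O(1)}y^{1/2}$. So $U$ differs from its constant term by $O(|2ns|^{O(1)}y^{-1/2})$. The constant term is
\[
y^{1-s}\sum_{c\geq1}\frac{S(0,n;c)}{c^{2s}}\int_{-\infty}^\infty e\Big(\frac{-n}{c^2y(t+i)}\Big)\frac{dt}{(1+t^2)^s}.
\]
This converges absolutely for $\Re(s)>1/2$, since $|S(0,n;c)|\leq n$. The exponential is $1+O(n/y)$, and replacing it by $1$ gives $\phi(s)y^{1-s}$.
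\end{proof}

\begin{proof}[Proof of Proposition \ref{weyl}]
We may assume that $\Re(s)\leq2$. We call a function \emph{admissible} if it is holomorphic for $\Re(s)>1/2$ and is $O(|2Dns|^{O(1)})$ for $\frac12+\varepsilon\leq\Re(s)\leq2$. The roots $t\bmod c$ of $t^2+D$ correspond to the $\Gamma_\infty$--orbits of the integral forms $Q=[c,-2t,(t^2+D)/c]$ of discriminant $-4D$. Let $\rho=\sqrt{|D|}$.

Suppose first that $D>0$, and let $\tau_Q=(t+i\rho)/c$. Summing over the classes of positive definite forms, we have
\[
\sum_{[Q]}\frac{U(\tau_Q,s)}{|\Gamma_Q|}=\sum_{c\geq1}W(D,n;c)\Big(\frac\rho c\Big)^se^{-2\pi n\rho/c}.
\]
There are $O(D)$ classes, and their reduced points have height at most $\rho$. So the left side is admissible by Lemma \ref{poincare}. On the right we write the exponential as $1+O(n\rho/c)$. By the trivial bound for $W$, the $O$--term gives an admissible function. Hence $\mathcal W(s)$ is admissible.

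Now let $D<0$. Let $S_Q$ be the geodesic joining the roots of $Q$, and put
\[
I(s)=\sum_{[Q]}\int_{\Gamma_Q\backslash S_Q}U(\tau,s)\frac{|d\tau|}{y}.
\]
We unfold for $\Re(s)>1$. The forms $Q$ and $-Q$ have the same geodesic, so the forms with $c\neq0$ contribute
\[
2\sum_{c\geq1}W(D,n;c)\Big(\frac\rho c\Big)^s\int_0^\pi e\Big(\frac{n\rho e^{i\theta}}{c}\Big)(\sin\theta)^{s-1}d\theta.
\]
Forms with $c=0$ exist only if $\rho\in\mathbb Z$. They then fall into $4\rho$ orbits under $\Gamma_\infty$, each contributing a root of unity times $\Gamma(s)(2\pi n)^{-s}$. As before, we deduce that
\begin{equation}\label{cycle}
I(s)-2\rho^s\frac{\sqrt\pi\,\Gamma(\frac s2)}{\Gamma(\frac{s+1}2)}\mathcal W(s)\quad\text{is admissible}.
\end{equation}

If $\rho\notin\mathbb Z$, the geodesics are closed and stay at height at most $\rho$. Their total length is $O(|D|)$ by the class number formula. Thus $I(s)$ is admissible, and so is $\mathcal W(s)$.

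If $\rho\in\mathbb Z$, there are $2\rho$ classes, represented by $[0,2\rho,j]$ with $0\leq j<2\rho$. In the standard fundamental domain, the part of their geodesics above height $2\rho$ consists of $4\rho$ vertical rays. The rest has total length $O(\rho\log2\rho)$. By Lemma \ref{poincare}, $I(s)$ differs by an admissible function from
\[
4\rho\,\phi(s)\int_{2\rho}^\infty y^{-s}dy=4\rho\,\phi(s)\frac{(2\rho)^{1-s}}{s-1}.
\]
Together with \eqref{cycle}, this gives the bound. It also shows that the residue of $\mathcal W$ at $s=1$ is $2\phi(1)/\pi=12\sigma_{-1}(n)/\pi^2$.
\end{proof}

\section{Main propositions}

We study the series
\[
\mathcal Z(\bs,z)=\sum_{k\ \mathrm{even}}(k-1)^{-z}\sum_{f\in H_k}\omega_f\Lambda_f(s_1)\Lambda_f(s_2)\Lambda_f(s_3).
\]
Fix an even integer $\sigma>2A_0+12$. By \eqref{trivial}, the series converges absolutely and is bounded for $|\Re(s_j)|\leq\sigma$ and $\Re(z)\geq3\sigma+2$. It is even in each $s_j$.

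For $\Re(s_j)=\sigma$ and a function $B$ on $(0,\infty)$, let
\[
\mathcal K[B]=\sum_{d,n_1,n_2,n_3,c\geq1}\frac{\mu^2(d)}{d^{1+s_2+s_3}\prod_jn_j^{1/2+s_j}}\,\frac{S(n_1^2,(dn_2n_3)^2;c)}{c}\,B\Big(\frac{4\pi dn_1n_2n_3}{c}\Big).
\]
The Kloosterman sum is at most $n_1\tau(c)c^{1/2}$ in absolute value. Hence
\begin{equation}\label{Kbound}
\mathcal K[B]\ \text{converges absolutely and is }O(1)\text{ if }B(x)\ll x+x^{\sigma-2}.
\end{equation}
In particular, for $2-\sigma\leq\Re(w)\leq-1$ we may define
\[
\mathcal Y^\pm(\bs,w)=\mathcal K\big[e^{\pm ix}(x/4\pi)^{-w}\big].
\]
We put
\begin{equation}\label{unu}
u_j=\tfrac12-s_j-w,\qquad\nu=\tfrac12+\Sigma+2w.
\end{equation}

\begin{proposition}\label{dual}
Let $\Re(s_j)=\sigma$. The function $u_1u_2u_3(\nu-1)\mathcal Y^\pm(\bs,w)$ continues holomorphically to $-3\sigma/2<\Re(w)\leq-2$, with polynomial growth in $\bs$ and $w$. In the variable $\nu$, the residue of $\mathcal Y^\pm$ at $\nu=1$ is
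\[
\frac{12}{\pi^2}\sum_{-\ell_1\ell_2\ell_3=\square\neq0}r(\bl)\prod_{j=1}^3\Gamma(u_j)(\pm2\pi i\ell_j)^{-u_j}.
\]
\end{proposition}

\begin{proof}
Let $u$ be the common real part of the $u_j$. Then $\Re(w)=\frac12-\sigma-u$ and $\Re(\nu)=\sigma+\frac32-2u$. We have
\[
\mathcal Y^\pm(\bs,w)=\sum_{c,d\geq1}\frac{\mu^2(d)c^{w-1}}{d^{1+s_2+s_3+w}}\sum_{n_1,n_2,n_3\geq1}S\big(n_1^2,(dn_2n_3)^2;c\big)e\Big(\pm\frac{2dn_1n_2n_3}c\Big)\prod_jn_j^{u_j-1}.
\]
Split each $n_j$ into residue classes modulo $c$. Up to a factor of polynomial growth,
\[
\sum_{1\leq n\leq c}\big|u_j\,c^{u_j-1}\zeta(1-u_j,n/c)\big|\ll c^{\max(0,u)}\log2c.
\]
We bound the Kloosterman sum by $c$. For $u\leq\sigma/2-1$ and $\Re(w)\leq-2$ we have $\Re(w)+3\max(0,u)\leq-3/2$, so the sums over $c$ and $d$ converge absolutely. This gives the continuation in the range $u\leq\sigma/2-1$.

Suppose next that $\sigma/2-2\leq u\leq\sigma/2-1$. We apply \eqref{hurwitz} to each $n_j$. In the case of the minus sign we also change the signs of all $n_j$ and $\ell_j$. Since $w-1+\sum_j(u_j-1)=-2-\nu$ and $1+s_2+s_3+w=\nu+u_1$, we get
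\[
\mathcal Y^\pm(\bs,w)=\sum_{\ell_1\ell_2\ell_3\neq0}\ \prod_j\Gamma(u_j)(\pm2\pi i\ell_j)^{-u_j}\sum_{c,d\geq1}\frac{\mu^2(d)\,\mathcal S(\bl,d;c)}{d^{\nu+u_1}c^{2+\nu}}.
\]
This converges absolutely, because $|\mathcal S|\leq c^4$ and $\Re(\nu)\geq7/2$. Renaming $d\ell_1$ as $\ell_1$ and putting $q=cd$, we obtain
\begin{equation}\label{Ydual}
\mathcal Y^\pm(\bs,w)=\sum_{\ell_1\ell_2\ell_3\neq0}\ \prod_j\Gamma(u_j)(\pm2\pi i\ell_j)^{-u_j}\sum_{q\geq1}\frac{\mathcal T(\bl;q)}{q^\nu}.
\end{equation}

By Lemma \ref{complete} and Proposition \ref{weyl}, the sum over $q$ continues to $\Re(\nu)>1/2$, that is, to $\Re(w)>-3\sigma/2$. After multiplication by $\nu-1$ it is holomorphic, and it is $O_\varepsilon(|\ell_1\ell_2\ell_3\nu|^{A_0+3})$ for $\Re(\nu)\geq1/2+\varepsilon$. Its residue at $\nu=1$ is $12r(\bl)/\pi^2$ if $-\ell_1\ell_2\ell_3$ is a square, and zero otherwise. As $\sigma/2-2>A_0+4$, the sum over $\bl$ in \eqref{Ydual} converges absolutely for all $u\geq\sigma/2-2$ in this range. Finally, $\Gamma(u_j)(\pm i)^{-u_j}$ has polynomial growth by Stirling's formula.
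\end{proof}

Let
\[
Q(\bs,z)=(z-\tfrac12)\prod_{\eta\in\{\pm1\}^3}\prod_{l=0}^{3\sigma}(z-1-\eta\cdot\bs+l).
\]
This polynomial is even in each $s_j$.

\begin{proposition}\label{right}
Let $\Re(s_j)=\sigma$. Then $Q(\bs,z)\mathcal Z(\bs,z)$ continues holomorphically to $\Re(z)>0$. The continuation is continuous in $(\bs,z)$ and has polynomial growth. The residues of $\mathcal Z$ at $z=1+\Sigma$ and $z=1/2$ are $A(\bs)/2$ and $R(\bs)$, respectively.
\end{proposition}

\begin{proof}
For $\Re(v)>1$ let
\[
\mathcal D(v)=\sum_{k\ \mathrm{even}}(k-1)^{-v}\sum_{f\in H_k}\omega_f\prod_jL(\tfrac12+s_j,\sym f).
\]
By Lemma \ref{hecke} and \eqref{petersson},
\begin{equation}\label{D}
\mathcal D(v)=(1-2^{-v})\zeta(v)Z(\bs)+2\pi\zeta^*(\bs)\mathcal K[B_v].
\end{equation}
For $\Re(v)\geq4-2\sigma$, the trivial bounds for $B_v$ and Lemma \ref{bessel} with $J=0$ give $B_v(x)\ll(1+|v|)^C(x+x^{\sigma-2})$. By \eqref{Kbound}, $\mathcal K[B_v]$ is holomorphic with polynomial growth in this range.

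For $-3\sigma<\Re(v)\leq6-2\sigma$ we use Lemma \ref{bessel} with $J=\sigma/2+2$. Let $E_v(x)$ be the difference between $B_v(x)$ and the sum in that lemma. Up to a power of $|v|$, we have $E_v(x)\ll x^{\sigma-2}$ for $x\geq1$. We also have $E_v(x)\ll x$ for $x\leq1$, because $\Re(v)/2+j\leq4-\sigma/2<-2$ for $j<J$. Hence
\begin{equation}\label{KB}
\mathcal K[B_v]=\sum_\pm\sum_{j<J}b_j^\pm(v)(4\pi)^{-v/2-j}\,\mathcal Y^\pm(\bs,\tfrac v2+j)+\mathcal K[E_v],
\end{equation}
where the last term is holomorphic with polynomial growth. The identity holds at first for $4-2\sigma\leq\Re(v)\leq6-2\sigma$. Proposition \ref{dual} then continues $\mathcal D(v)$ to $\Re(v)>-3\sigma$.

By Stirling's formula there are polynomials $p_l$, with $p_0=1$, such that
\[
\prod_j\frac{\Gamma(k-\frac12+s_j)}{\Gamma(k-\frac12)}=\sum_{l=0}^{3\sigma}p_l(\bs)(k-1)^{\Sigma-l}+O\big(|\bs|^Ck^{-1}\big).
\]
(When $|\bs|^2>k$ this is trivial, as the left side is $O(k^{3\sigma})$.) Therefore
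\begin{equation}\label{ZD}
\mathcal Z(\bs,z)=g(s_1)g(s_2)g(s_3)\sum_{l=0}^{3\sigma}p_l(\bs)\mathcal D(z-\Sigma+l),
\end{equation}
up to a series which converges absolutely and has polynomial growth for $\Re(z)>0$. The poles of \eqref{ZD} come from $\zeta(v)$ in \eqref{D}, and from the factors $u_1,u_2,u_3$ and $\nu-1$ in Proposition \ref{dual}. They lie at $z=1+\Sigma-l$, $z=1+\Sigma-2s_j-l$ and $z=1/2-l$, with integers $l\geq0$. In each term, the corresponding linear factors which vanish in $\Re(z)>0$ are distinct factors of $Q$. This proves the claims about the continuation. The pole at $z=1+\Sigma$ comes only from $\zeta(v)$ with $l=0$, and its residue is $A(\bs)/2$.

The pole at $z=1/2$ comes only from $l=0$ in \eqref{ZD} and $j=0$ in \eqref{KB}. For these terms $\nu=z+1/2$, and at the pole
\[
w=\frac14-\frac\Sigma2,\qquad u_j=\frac14+\frac\Sigma2-s_j,\qquad u_1+u_2+u_3=1-w.
\]
We insert the residue from Proposition \ref{dual} and the value of $b_0^\pm$. Writing $\eta_j$ for the sign of $\ell_j$, the sum over all signs is
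\begin{align*}
\sum_\pm\pm i(\pm i)^{-w}\sum_{\eta_1\eta_2\eta_3=-1}\prod_j(\pm i\eta_j)^{-u_j}
&=2\cos\pi(u_1+u_2+u_3)+2\sum_j\cos\pi u_j\\
&=8\prod_{i<j}\cos\frac{\pi(u_i+u_j)}2=8\prod_j\cos\Big(\frac\pi4+\frac{\pi s_j}2\Big).
\end{align*}
The numerical factors combine to give
\[
2\pi\cdot\frac{(8\pi)^{-w}}{4\sqrt\pi}\cdot\frac{12}{\pi^2}(2\pi)^{w-1}\cdot8=\frac{24\cdot4^{-w}}{\pi^{5/2}}.
\]
Lemma \ref{euler} evaluates the sum over the $|\ell_j|$, and the residue equals
\[
\frac{24\cdot4^{-w}}{\pi^{5/2}}\,\Gamma\Big(\frac14+\frac\Sigma2\Big)\zeta(\tfrac12+\Sigma)\prod_jg(s_j)\cos\Big(\frac\pi4+\frac{\pi s_j}2\Big)\zeta(\tfrac12+s_j)\Gamma(u_j)\zeta(2u_j).
\]
By the functional equation $\xi(s)=\xi(1-s)$,
\[
\Gamma\Big(\frac14+\frac\Sigma2\Big)\zeta(\tfrac12+\Sigma)\prod_j\Gamma(u_j)\zeta(2u_j)=\pi^{1+\Sigma}\prod_{\pm,\pm}\xi(\tfrac12+s_1\pm s_2\pm s_3).
\]
Also $4^{-w}=2^{\Sigma-1/2}$ and $\Gamma(\frac34+\frac s2)\cos(\frac\pi4+\frac{\pi s}2)=\pi/\Gamma(\frac14-\frac s2)$. Substituting these, we arrive at \eqref{defR}.
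\end{proof}

\begin{proposition}\label{centre}
The function $Q(\ba,z)\mathcal Z(\ba,z)$ continues holomorphically to the region $|\Re(\alpha_j)|<\sigma$, $\Re(z)>0$. It has polynomial growth in $z$, locally uniformly in $\ba$. For generic $\ba$ near $0$, the residues of $\mathcal Z$ at $z=1+\eta\cdot\ba$ and $z=1/2$ are $A(\eta\ba)/2$ and $R(\ba)$, respectively.
\end{proposition}

\begin{proof}
The function $Q\mathcal Z$ is even in each of the first three variables. For large $\Re(z)$, Cauchy's formula therefore gives
\[
Q(\ba,z)\mathcal Z(\ba,z)=\frac1{(2\pi i)^3}\int_{(\sigma)}\int_{(\sigma)}\int_{(\sigma)}Q(\bs,z)\mathcal Z(\bs,z)\prod_{j=1}^3\frac{2s_je^{s_j^2-\alpha_j^2}}{s_j^2-\alpha_j^2}\,ds_j.
\]
By Proposition \ref{right}, the right side gives the continuation and the bound.

Now apply this conclusion with $\sigma+2$ in place of $\sigma$. The residues at $z=1+\Sigma$ and $z=1/2$ are then meromorphic functions of $\bs$ on the convex domain $|\Re(s_j)|<\sigma+2$, $\Re(\Sigma)>-1$. By Proposition \ref{right} they agree with $A(\bs)/2$ and $R(\bs)$ on $(\sigma+i\mathbb R)^3$, and hence everywhere. The residues for the other $\eta$ follow because $\mathcal Z$ is even in each $\alpha_j$.
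\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

Let $\widetilde h(z)=\int_0^\infty h(t)t^{z-1}dt$. This function is entire and decays faster than any power in vertical strips. By Mellin inversion, the moment in Theorem \ref{thm2} equals
\[
\frac1{2\pi i}\int_{(3\sigma+2)}\mathcal Z(\ba,z)\widetilde h(z)K^zdz.
\]
Using Proposition \ref{centre}, we move the contour to $\Re(z)=\varepsilon$. The zeros $z=1+\eta\cdot\ba-l$ of $Q$ with $l\geq1$ have real part at most $3\varepsilon/4$. So the new integral is $O(K^\varepsilon)$, uniformly in $\ba$. For generic $\ba$, the poles we cross contribute
\[
\frac12\sum_\eta A(\eta\ba)\widetilde h(1+\eta\cdot\ba)K^{1+\eta\cdot\ba}+R(\ba)\widetilde h(\tfrac12)K^{1/2},
\]
which is the stated main term. Moreover,
\[
\frac12\sum_\eta A(\eta\ba)t^{\eta\cdot\ba}=\frac1{2\pi i}\oint_{|z-1|=1/4}\mathcal Z(\ba,z)t^{z-1}dz
\]
is holomorphic in $\ba$. Theorem \ref{thm2} follows for all $\ba$ by continuity.

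For Theorem \ref{thm1} we take $\ba=0$, and put
\begin{equation}\label{defP}
P(x)=\lim_{\ba\to0}\sum_{\eta\in\{\pm1\}^3}A(\eta\ba)e^{(\eta\cdot\ba)x}.
\end{equation}
The function $A(\ba)\prod_{i\leq j}(\alpha_i+\alpha_j)$ is holomorphic at $0$, so $P$ is a polynomial of degree at most $6$. Its leading coefficient is computed in Section \ref{check}. Finally, $\Gamma(\frac14)\Gamma(\frac34)=\pi\sqrt2$ gives
\[
R(0)=\frac{12\sqrt{2\pi}\,\Gamma(\frac14)\zeta(\frac12)^7}{\Gamma(\frac34)^3}=\frac{6\,\Gamma(\frac14)^4\zeta(\frac12)^7}{\pi^{5/2}}.
\]

\section{Proof of Corollary \ref{cor}}

Let $\ba_0=(0,0,1/2)$. The definition of $\omega_f$ gives
\[
L(\tfrac12,\sym f)^2=\frac{(k-1)\Gamma(k-\frac12)}{2\pi^2g(\frac12)\Gamma(k)}\,\omega_f\Lambda_f(0)^2\Lambda_f(\tfrac12).
\]
The first factor on the right has an asymptotic expansion $\sum_{l\geq0}c_l(k-1)^{1/2-l}$. By \eqref{trivial}, we obtain
\[
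\sum_{k\ \mathrm{even}}(k-1)^{-z}\sum_{f\in H_k}L(\tfrac12,\sym f)^2=\sum_{l=0}^{3\sigma}c_l\,\mathcal Z(\ba_0,z-\tfrac12+l),
\]
up to a series which converges absolutely for $\Re(z)>1/2$. By Proposition \ref{centre}, the only possible poles of $\mathcal Z(\ba_0,z)$ in $\Re(z)>0$ are at $z=3/2$, of order at most $4$, and at $z=1/2$. So the series on the left continues to $\Re(z)>1/2$, with polynomial growth away from $z=2$ and $z=1$. Its pole at $z=2$ has order at most $4$. The corollary follows by Mellin inversion, on moving the contour to $\Re(z)=1/2+\varepsilon$.

\section{Checking the coefficients}\label{check}

We first compare $P$ with the random matrix prediction. By \eqref{defA} and \eqref{defP}, the coefficient of $x^6$ is
\[
\frac{\zeta(3/2)}{6!\,\zeta(3)}\sum_\eta\frac{(\eta\cdot\ba)^6}{\prod_{i\leq j}(\eta_i\alpha_i+\eta_j\alpha_j)}.
\]
The sum is homogeneous of degree $0$, and it is constant because the limit \eqref{defP} exists. At $\ba=(1,2,3)$ it equals $2(\frac{81}5-\frac{128}{15}+\frac13)=16$. The leading coefficient is therefore $\zeta(3/2)/45\zeta(3)$. Here
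\[
\frac1{45}=2^6\prod_{j=1}^3\frac{j!}{(2j)!}
\]
is the constant found by Keating and Snaith \cite{KS} for the third moment over $\mathrm{USp}(2N)$.

The constant in $R$ can also be tested. The polar hyperplanes $z=1+\Sigma$ and $z=1/2$ meet where $\Sigma=-1/2$. Since $Q\mathcal Z$ is holomorphic, $A(\bs)/2+R(\bs)$ must be regular at a generic point with $\Sigma=-1/2$. The factor $\zeta(\frac32+\Sigma)$ gives $A(\bs)/2$ a simple pole there, with residue
\[
\frac{3\sqrt2}{\pi^{5/4}\Gamma(\frac34)^3}\prod_{j=1}^3\Gamma\Big(\frac34+\frac{s_j}2\Big)\zeta(1+2s_j)\zeta(\tfrac12-s_j).
\]
In \eqref{defR}, the factor $\xi(\frac12+\Sigma)$ has residue $-1$, and the other three factors of the last product become $\xi(1+2s_j)$. Using $\xi(\frac12+s_j)=\xi(\frac12-s_j)$ and the duplication formula, we find that the residue of $R$ is exactly the negative of the expression above.

\end{document}
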